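\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ques*}{Question}
\numberwithin{equation}{section}

\newcommand\ip[2]{\langle{#1},{#2}\rangle}
\newcommand\dd{{\mathrm d}}
\newcommand\BR{\mathbb{R}}
\newcommand\II{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Homotopic Criteria under a Ricci Lower Bound]{Homotopic Criteria for Area-Decreasing Maps under a Ricci Lower Bound Alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A version of the Bonnet--Myers theorem for areas is proved. Let $M$ be a closed $n$-manifold with $\Ric\geq n-1$, and make no assumption on its sectional curvature. A map from $M$ to the unit $m$-sphere is null-homotopic if its $2$-dilation is less than $\delta_n\sqrt{(n-1)/(m-1)}$, where $\delta_n$ is explicit and tends to $1$. This is asymptotically sharp as $n\to\infty$ and $m/n\to1$. In particular, every area-decreasing map is null-homotopic when $n-m\geq6n^{2/3}$. With the factor $1/4$, the criterion extends to all compact symmetric targets of curvature at most $1$. The homotopy is a harmonic map heat flow twisted by a slowly varying connection, and its energy density is controlled by the L\'evy--Gromov isoperimetric inequality.
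\end{abstract}

\maketitle

\section{Introduction}

Our point of departure is the following theorem of Tsai, Tsui and Wang, stated here for maps into the unit sphere $S^m$. Manifolds are connected, maps are smooth, and $\kappa$ denotes sectional curvature.

\begin{thm}[\cite{TTW}] \label{thm_TTW}
Let $M$ be a closed Riemannian manifold of dimension $n\geq m\geq2$ with $\Ric_M\geq m-1$ and $\kappa_M>-1$. If $n>m$, suppose also that $\kappa_M\geq0$. Then every area-decreasing map $M\to S^m$ is null-homotopic.
\end{thm}

Results of this kind go back to Gromov \cite{Gr96}, who proved that a map between round spheres is null-homotopic if it contracts areas strongly enough. Tsui and Wang \cite{TW} showed by mean curvature flow that decreasing areas suffices. Their theorem was extended in \cite{LL, SS, ASS, TTW, LTW}. In dimensions $n\geq4$, each of these extensions needs more of the curvature of $M$ than its Ricci tensor: a lower bound on the sectional, the bi-Ricci, or the $1$-isotropic curvature.

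For lengths, the Ricci tensor is enough. If $\Ric_M\geq n-1$, then $M$ has diameter at most $\pi$ by the Bonnet--Myers theorem, so a map $M\to S^m$ with Lipschitz constant less than $1$ is not onto. Lee and Wan \cite{LW} obtained a criterion under a Ricci bound for a larger class of maps with bounded differential; see also \cite{HT}. They remarked that area non-increasing maps seemed beyond the reach of their method. To our knowledge, for $n\geq4$ and $2\leq m<n$ it was not known whether $\Ric_M\geq n-1$ gives \emph{any} threshold for areas that is independent of $M$. This article provides one, with the asymptotically optimal constant.

Let $\lambda_1\geq\lambda_2\geq\cdots$ be the singular values of the differential of $f:M\to N$. The $2$-dilation of $f$ is
\[ \Dil_2f=\max_M\lambda_1\lambda_2 , \]
and $f$ is area-decreasing if $\Dil_2f<1$. The difficulty is that this condition is not convex in $\dd f$ and puts no bound on $\lambda_1$.

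We do not try to preserve the condition along a flow. Instead, we associate to $f:M\to S^m$ a path of metric connections $\nabla^s$, $0\leq s\leq1$, on $M\times\BR^{m+1}$. The connection $\nabla^0$ is trivial, $f$ is parallel for $\nabla^1$, and every $\nabla^s$ has curvature bounded by $\Dil_2f$. We then solve
\begin{equation} \label{flow}
\partial_tu=(\Delta^{s(t)}u)^\top ,\qquad u(\cdot,0)=f ,\qquad s(t)=\max\{1-\varepsilon t,0\} .
\end{equation}
Here $\Delta^s$ is the Laplacian of $\nabla^s$, and $\top$ is the projection to the tangent space of the target. The twisted energy density $|\nabla^su|^2$ is initially zero, however large $\lambda_1$ may be. The size of $\lambda_1$ affects only the choice of $\varepsilon$.

Here are the main theorems.

\begin{thm} \label{thm_sphere}
Let $M$ be a closed Riemannian manifold of dimension $n\geq m\geq2$ with $\Ric_M\geq n-1$. Suppose that $f:M\to S^m$ satisfies
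\[ \Dil_2f<\delta_n\sqrt{\frac{n-1}{m-1}} ,\qquad\text{where}\quad \delta_n=\frac{1}{1+3(n-1)^{-1/3}} . \]
Then, for all small $\varepsilon>0$, the flow \eqref{flow} exists for all time and $\max_M|\dd u|$ decays exponentially. In particular, $f$ is null-homotopic.
\end{thm}

The connections and the flow are defined for every compact symmetric target.

\begin{thm} \label{thm_symm}
Let $M$ be a closed Riemannian $n$-manifold with $\Ric_M\geq n-1$, and let $N$ be a compact symmetric space with $\kappa_N\leq1$. Assume that $r=\min\{n,\dim N\}\geq2$. Then the conclusion of Theorem \ref{thm_sphere} holds for every $f:M\to N$ with
\[ \Dil_2f<\frac14\sqrt{\frac{n-1}{r-1}} . \]
In particular, it holds in all dimensions if $\Dil_2f<\frac14$.
\end{thm}

Theorem \ref{thm_sphere} gives the full area-decreasing criterion for most pairs of dimensions.

\begin{cor} \label{cor_area}
Let $M$ be a closed $n$-manifold with $\Ric_M\geq n-1$, and let $m\geq2$. If $n-m\geq6n^{2/3}$, or if $n>4m$, then every map $f:M\to S^m$ with $\Dil_2f\leq1$ is null-homotopic.
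\end{cor}

It also determines the asymptotic value of the best constant.

\begin{cor} \label{cor_limit}
Let $D(n)$ be the infimum of $\Dil_2f$ over all homotopically non-trivial maps from closed $n$-manifolds with $\Ric\geq n-1$ to unit spheres of dimension at least two. Then $\delta_n\leq D(n)\leq1$. In particular, $D(n)\to1$ as $n\to\infty$.
\end{cor}

Section \ref{sec_pre} constructs the connections and the flow. Section \ref{sec_evol} derives the evolution equation of the energy density and proves a comparison principle for it. The main theorems are proved in section \ref{sec_main}. Section \ref{sec_cor} contains the corollaries and some examples, and section \ref{sec_comments} compares the method with earlier ones.

\section{Preliminaries} \label{sec_pre}

Let $N$ be a compact symmetric space with $\kappa_N\leq1$. Let $G$ be the identity component of its isometry group, with Lie algebra $\mathfrak g$. By Moore's theorem \cite{Mo}, there is an isometric embedding $N\subset\BR^\ell$ such that $G$ acts by orthogonal linear maps. Denote its second fundamental form by $\II$. The Killing field of $\xi\in\mathfrak g$ is $y\mapsto\xi y$.

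We use the following standard facts \cite{He}. Each $y\in N$ determines a splitting $\mathfrak g=\mathfrak k_y\oplus\mathfrak p_y$ with $[\mathfrak p_y,\mathfrak p_y]\subset\mathfrak k_y$. The Killing fields in $\mathfrak k_y$ vanish at $y$, and those in $\mathfrak p_y$ have zero covariant derivative at $y$. There is an invariant inner product on $\mathfrak g$ for which the splitting is orthogonal and $\xi\mapsto\xi y$ is an isometry $\mathfrak p_y\to T_yN$. Let $\theta:T_yN\to\mathfrak p_y$ be its inverse. Then $|[\theta X,\theta Y]|^2=\kappa_N(X\wedge Y)\,|X\wedge Y|^2$. Hence
\begin{equation} \label{sym1}
|\xi y|\leq|\xi| \qquad\text{and}\qquad |[\theta X,\theta Y]|\leq|X\wedge Y| .
\end{equation}

For $X,Y\in T_yN$ and $\xi\in\mathfrak g$, we also have
\begin{equation} \label{sym2}
\ip{X}{\xi Y}=-\ip{\xi}{[\theta X,\theta Y]} \qquad\text{and}\qquad \dd\theta(X,Y)=2[\theta X,\theta Y] .
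\end{equation}
Both sides of the first identity vanish for $\xi\in\mathfrak p_y$. For $\xi\in\mathfrak k_y$, it follows from $\xi Y=[\xi,\theta Y]y$ and the invariance of the inner product. For the second identity, note that $\theta$ is equivariant and that $\exp(t\,\theta X)$ induces parallel transport along the geodesic in the direction $X$. Thus $(\nabla_X\theta)Y=[\theta X,\theta Y]$.

For $N=S^m\subset\BR^{m+1}$ these objects are explicit:
\begin{equation} \label{sphere}
(\theta X)v=\ip{y}{v}X-\ip{X}{v}y ,\qquad [\theta X,\theta Y]v=\ip{X}{v}Y-\ip{Y}{v}X .
\end{equation}

Now fix $f:M\to N$, and set $\omega=f^*\theta$. Consider the metric connections
\[ \nabla^s=\dd-s\,\omega ,\qquad 0\leq s\leq1 , \]
on $M\times\BR^\ell$. Since $\omega f=\dd f$, we have $\nabla^1f=0$. By \eqref{sym2}, the curvature of $\nabla^s$ is
\begin{equation} \label{curv}
F(X,Y)=(s^2-2s)\,[\omega(X),\omega(Y)] .
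\end{equation}
As $|s^2-2s|\leq1$, it follows from \eqref{sym1} that
\begin{equation} \label{curv_bound}
|F(X,Y)|\leq(\Dil_2f)\,|X\wedge Y| .
\end{equation}

Let $\{e_i\}$ be an orthonormal frame of $M$. We write $\nabla_i$ for $\nabla^s_{e_i}$ coupled with the Levi-Civita connection of $M$. For a map $u:M\to N$, the vector
\[ u_i=\nabla_iu=\dd u(e_i)-s\,\omega_iu \]
is tangent to $N$. Differentiating a Killing field gives $(\xi Y)^\perp=\II(\xi y,Y)$, and therefore
\begin{equation} \label{normal}
(\nabla_iu_j)^\perp=\II(u_i,u_j) .
\end{equation}
Thus the flow \eqref{flow} reads
\[ \partial_tu=\sum_j\nabla_ju_j-H ,\qquad H=\sum_j\II(u_j,u_j) . \]

This is the harmonic map heat flow plus a tangent vector field that is smooth in $(x,s,u)$ and affine in $\dd u$. The standard theory of semilinear parabolic systems applies as in \cite{ES}. There is a unique solution for a short time, and it continues as long as $\max_M|\dd u|$ stays bounded. It is smooth on each of the two time intervals where $s(t)$ is linear.

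\section{The Evolution Equation of $|\nabla^su|^2$} \label{sec_evol}

Define a function $V$ and a vector field $Y$ on $M$ by
\[ V=\sum_i|u_i|^2 ,\qquad Y_j=\sum_i\ip{u_i}{F_{ij}u} . \]
The usual Bochner formula for $V$ contains the divergence of $F$, which involves second derivatives of $f$. We keep that term in divergence form.

\begin{lem} \label{lem_bochner}
Along the flow,
\begin{align*}
\tfrac12\partial_tV &\leq \dv\big(\tfrac12\nabla V+Y\big)+V^2-\sum_{i,j}\Ric_{ij}\ip{u_i}{u_j} \\
&\quad +\sum_{i,j}\ip{u_i}{F_{ij}u_j}+\frac14\sum_{i,j}|F_{ij}u|^2+|\dot s|\,|\dd f|\sqrt V .
\end{align*}
\end{lem}

\begin{proof}
Repeated indices are summed in this proof. We have $\partial_tu_i=\nabla_i\partial_tu-\dot s\,\omega_iu$. Since $H$ is normal to $N$, \eqref{normal} gives $-\ip{u_i}{\nabla_iH}=|H|^2$. Hence
\[ \tfrac12\partial_tV=\ip{u_i}{\nabla_i\nabla_ju_j}+|H|^2-\dot s\,\ip{u_i}{\omega_iu} . \]
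By \eqref{sym1}, the last term is at most $|\dot s|\,|\dd f|\sqrt V$.

The commutation formulas are
\[ \nabla_iu_j-\nabla_ju_i=F_{ij}u ,\qquad \nabla_i\nabla_ju_j=\nabla_j\nabla_iu_j+F_{ij}u_j-\Ric_{ij}u_j . \]
The first one shows that $\ip{u_i}{\nabla_iu_j}=\frac12\nabla_jV+Y_j$. It also shows that $\nabla_iu_j=S_{ij}+\frac12F_{ij}u$ with $S$ symmetric. It follows that
\begin{align*}
\ip{u_i}{\nabla_j\nabla_iu_j} &= \nabla_j\ip{u_i}{\nabla_iu_j}-\ip{\nabla_ju_i}{\nabla_iu_j} \\
&= \dv\big(\tfrac12\nabla V+Y\big)-|S|^2+\frac14\sum_{i,j}|F_{ij}u|^2 .
\end{align*}
Finally, by \eqref{normal}, the Gauss equation and $\kappa_N\leq1$,
\[ |H|^2-|S|^2\leq|H|^2-\sum_{i,j}|\II(u_i,u_j)|^2\leq\sum_{i,j}|u_i\wedge u_j|^2\leq V^2 . \qedhere \]
\end{proof}

Only the Ricci curvature of $M$ appears in Lemma \ref{lem_bochner}. The terms containing $F$ are controlled by the $2$-dilation.

\begin{lem} \label{lem_F}
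Let $D=\Dil_2f$ and $r=\min\{n,\dim N\}$. Then
\begin{enumerate}
\item $|Y|\leq D\sqrt{(r-1)V}$;
\item $\sum_{i,j}\ip{u_i}{F_{ij}u_j}\leq(r-1)DV$;
\item $\sum_{i,j}|F_{ij}u|^2\leq r(r-1)D^2$;
\item $\sum_{i,j}|F_{ij}u|^2\leq2(r-1)D^2$ if $N=S^m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e$ be a unit tangent vector of $M$, and consider the linear map $X\mapsto F(X,e)u$. Its operator norm is at most $D$, by \eqref{sym1} and \eqref{curv_bound}. It is zero if $\dd f(e)=0$, and in any case it vanishes on $\ker\dd f+\BR e$. So its rank is at most $r-1$, and $\sum_i|F(e_i,e)u|^2\leq(r-1)D^2$. The Cauchy--Schwarz inequality gives (1).

Choose the frame so that $\dd f(e_i)=\lambda_iv_i$ for $i\leq r$, with $v_1,\dots,v_r$ orthonormal, and $\dd f(e_i)=0$ for $i>r$. Then $F_{ij}=0$ unless $i,j\leq r$ and $i\neq j$. This proves (3). By \eqref{sym1} and \eqref{sym2},
\[ \sum_{i,j}\ip{u_i}{F_{ij}u_j}\leq D\sum_{\substack{i,j\leq r\\ i\neq j}}|u_i|\,|u_j|\leq(r-1)DV , \]
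which is (2). If $N=S^m$, then \eqref{sphere} and \eqref{curv} give
\[ |F_{ij}u|^2\leq D^2\big(\ip{u}{v_i}^2+\ip{u}{v_j}^2\big) . \]
Summing over $i\neq j$ and using $|u|=1$ proves (4).
\end{proof}

From now on, write $K=n-1$ and assume that $\Ric_M\geq K$.

\begin{thm} \label{thm_evol}
Suppose that $\Dil_2f<\delta\sqrt{K/(r-1)}$ for some $\delta\in(0,1)$. Let $c=\delta^2/(2K)$ if $N$ is a unit sphere, and $c=\delta^2/2$ otherwise. Set
\begin{equation} \label{def_R}
R(y)=y^2-(1-\delta)y+c .
\end{equation}
If $\varepsilon$ is small enough, then $U=V/K$ and $Z=Y/K$ satisfy
\begin{equation} \label{main_ineq}
\tfrac12\partial_tU\leq\dv\big(\tfrac12\nabla U+Z\big)+K\,R(U) ,\qquad |Z|\leq\delta\sqrt U .
\end{equation}
\end{thm}

\begin{proof}
Write $D=\delta_0\sqrt{K/(r-1)}$ with $\delta_0<\delta$. Then $|Z|\leq\delta_0\sqrt U$. Since $r-1\leq K$, we have $(r-1)D\leq\delta_0K$ and $r\leq2K$. Lemmas \ref{lem_bochner} and \ref{lem_F} now give
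\[ \tfrac12\partial_tU\leq\dv\big(\tfrac12\nabla U+Z\big)+K\Big(U^2-(1-\delta_0)U+\frac{\delta_0^2}{\delta^2}\,c\Big)+\varepsilon|\dd f|\sqrt{U/K} . \]
As $2\sqrt U\leq1+U$ and $\delta_0<\delta$, the last term is absorbed when $\varepsilon\max_M|\dd f|$ is small.
\end{proof}

\subsection{A Comparison Principle}

There is no pointwise bound on $\dv Z$, so the maximum principle does not apply to \eqref{main_ineq}. We compare distributions of values instead.

Let $v$ be the Riemannian measure of $M$, normalized to have mass one. Let $\dd\nu=I(\rho)\,\dd\rho$ be the probability measure on $[-\frac\pi2,\frac\pi2]$ whose density $I$ is proportional to $\cos^K\rho$. This is the distribution of the latitude on $S^n$. The L\'evy--Gromov inequality \cite[Appendix C]{Gr99} states that, for every open set $\Omega\subset M$ with smooth boundary,
\begin{equation} \label{LG}
v(\Omega)=\nu\big([\rho,\tfrac\pi2]\big) \quad\Longrightarrow\quad \frac{\Vol_{n-1}(\partial\Omega)}{\Vol_n(M)}\geq I(\rho) .
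\end{equation}

Fix $\delta\in(0,1)$ and $c>0$, and let $R$ be given by \eqref{def_R}. Write $y_+=\max\{y,0\}$.

\begin{defn}
A \emph{barrier} is a function $z\in C^1[-\frac\pi2,\frac\pi2]$ with $z'\geq\delta$ and $z(-\frac\pi2)<0<z(\frac\pi2)$, such that
\begin{equation} \label{barrier}
K\int_\rho^{\pi/2}R(z_+^2)\,\dd\nu<z_+(\rho)\,\big(z'(\rho)-\delta\big)\,I(\rho) \qquad\text{for } -\tfrac\pi2\leq\rho<\tfrac\pi2 .
\end{equation}
For a barrier $z$ and a smooth function $U\geq0$ on $M$, set
\[ \Psi(k)=\int_M(U-k)_+\,\dd v ,\qquad \bar\Psi(k)=\int(z_+^2-k)_+\,\dd\nu ,\qquad \bar k=z(\tfrac\pi2)^2 . \]
We write $U\prec z$ if $\Psi(k)<\bar\Psi(k)$ for all $k\in[0,\bar k)$.
\end{defn}

This integral condition contains a pointwise bound.

\begin{lem} \label{lem_max}
If $\Psi\leq\bar\Psi$ on $[0,\bar k)$, then $\max_MU<\bar k$.
\end{lem}

\begin{proof}
Suppose that $U$ has a maximum at $x_0$ with $U(x_0)\geq\bar k$. Since $U$ is smooth, $U\geq\bar k-C\operatorname{dist}(x_0,\cdot)^2$ for some $C$. Hence $\Psi(\bar k-h)\geq C_1h^{1+n/2}$ for small $h>0$, with $C_1>0$. On the other hand, $z^2$ has positive derivative at $\frac\pi2$, and $I$ vanishes there to order $n-1$. Thus $\bar\Psi(\bar k-h)\leq C_2h^{1+n}$. This is a contradiction for small $h$.
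\end{proof}

\begin{thm} \label{thm_comp}
Let $z$ be a barrier. Suppose that a smooth function $U\geq0$ and a smooth vector field $Z$ satisfy \eqref{main_ineq} on $M\times[t_1,t_2]$. If $U\prec z$ at time $t_1$, then $U\prec z$ at every time in $[t_1,t_2]$.
\end{thm}

\begin{proof}
The relation $U\prec z$ is open in time. Indeed, by Lemma \ref{lem_max}, $\Psi$ vanishes on some interval $[k_1,\bar k)$ at all nearby times, and $[0,k_1]$ is compact. Suppose that the relation first fails at $t_0>t_1$. At this time $\Psi\leq\bar\Psi$ on $[0,\infty)$, and equality holds at some $k\in[0,\bar k)$. Everything below is evaluated at $t_0$. We will use the identity
\begin{equation} \label{taylor}
R(y)=R(k)+R'(k)(y-k)+2\int_k^\infty(y-\sigma)_+\,\dd\sigma \qquad\text{for } y\geq k .
\end{equation}

Suppose first that $k=0$. Then $\int_MU\,\dd v$ reaches the value $\bar\Psi(0)$ for the first time, so its time derivative is non-negative. But \eqref{main_ineq}, \eqref{taylor} and \eqref{barrier} at $\rho=-\frac\pi2$ give
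\[ \frac12\frac{\dd}{\dd t}\int_MU\,\dd v\leq K\int_MR(U)\,\dd v\leq K\int R(z_+^2)\,\dd\nu<0 . \]

Hence $k>0$. Write $k=z(\rho)^2$ with $z(\rho)>0$, and set $\Lambda=2z(\rho)z'(\rho)$. The function $\bar\Psi$ is $C^2$ near $k$, with
\[ \bar\Psi'(k)=-\nu\big([\rho,\tfrac\pi2]\big) ,\qquad \bar\Psi''(k)=I(\rho)/\Lambda . \]
The convex function $\Psi$ touches $\bar\Psi$ from below at $k$. So both of its one-sided derivatives at $k$ equal $\bar\Psi'(k)$, which means that
\begin{equation} \label{same_measure}
v(\{U>k\})=v(\{U\geq k\})=\nu\big([\rho,\tfrac\pi2]\big) .
\end{equation}
In particular $\{U=k\}$ has measure zero, and $\Psi(k)$ is differentiable in time at $t_0$. Since $t_0$ is the first time of contact,
\begin{equation} \label{time_der}
\int_{\{U>k\}}\partial_tU\,\dd v\geq0 .
\end{equation}
Integrating \eqref{taylor}, and using \eqref{same_measure}, $\Psi(k)=\bar\Psi(k)$ and $\Psi\leq\bar\Psi$, we also obtain
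\begin{equation} \label{reaction}
\int_{\{U>k\}}R(U)\,\dd v\leq\int_\rho^{\pi/2}R(z^2)\,\dd\nu .
\end{equation}

It remains to estimate the flux through $\{U=k\}$. As $k$ may be a critical value, we average over nearby levels. For small $h>0$, set
\[ \eta_h(y)=h^{-2}\big(h-|y-k|\big)_+ ,\qquad \chi_h(y)=\int_{-\infty}^y\eta_h . \]
The function $\eta_h$ has integral one. Since $\Psi$ touches $\bar\Psi$ from below,
\begin{equation} \label{density}
\int_M\eta_h(U)\,\dd v=\frac{\Psi(k+h)-2\Psi(k)+\Psi(k-h)}{h^2}\leq\frac{I(\rho)}{\Lambda}+o(1)
\end{equation}
as $h\to0$. By \eqref{same_measure}, the function $y\mapsto v(\{U>y\})$ is continuous at $k$. The coarea formula, Sard's theorem and \eqref{LG} therefore give
\begin{equation} \label{perimeter}
\int_M\eta_h(U)\,|\nabla U|\,\dd v\geq I(\rho)-o(1) .
\end{equation}

Integrate by parts and use $\frac12|\nabla U|^2\geq\Lambda|\nabla U|-\frac12\Lambda^2$. This yields
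\begin{multline*}
\int_M\chi_h(U)\dv\big(\tfrac12\nabla U+Z\big)\,\dd v \\
\leq-\big(\Lambda-\delta\sqrt{k+h}\big)\int_M\eta_h(U)\,|\nabla U|\,\dd v+\frac{\Lambda^2}2\int_M\eta_h(U)\,\dd v .
\end{multline*}
Since $\Lambda\geq2\delta\sqrt k$, the factor $\Lambda-\delta\sqrt{k+h}$ is positive for small $h$. By \eqref{density} and \eqref{perimeter}, the right-hand side is at most
\[ -\big(\tfrac12\Lambda-\delta\sqrt k\big)I(\rho)+o(1)=-z(\rho)\big(z'(\rho)-\delta\big)I(\rho)+o(1) . \]
Now multiply \eqref{main_ineq} by $\chi_h(U)$, integrate over $M$, and let $h\to0$. With \eqref{time_der} and \eqref{reaction}, we find
\[ 0\leq-z(\rho)\big(z'(\rho)-\delta\big)I(\rho)+K\int_\rho^{\pi/2}R(z^2)\,\dd\nu . \]
This contradicts \eqref{barrier}.
\end{proof}

\section{Proof of Main Theorems} \label{sec_main}

The construction of a barrier reduces to a differential inequality on $[0,\frac\pi2)$.

\begin{lem} \label{lem_ode}
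Let $z\in C^2[0,\frac\pi2]$ satisfy $z(0)=\beta>0$, $z'(0)=\delta$ and $z'\geq\delta$. Suppose that $J=z(z'-\delta)$ obeys
\begin{equation} \label{ode}
J\tan\rho-\frac{J'}K>z^4-(1-\delta)z^2+2c \qquad\text{on } [0,\tfrac\pi2) .
\end{equation}
Then $z$ extends to a barrier. In particular, a barrier exists if
\begin{equation} \label{linear}
1-\delta-2\sqrt{2c}>\frac{\pi^2\delta^2}4 .
\end{equation}
\end{lem}

\begin{proof}
For $\rho<0$, set $z=\beta+\delta\rho-\beta\rho^2$. The extension is $C^1$, with $z'\geq\delta$ and $z(-\frac\pi2)<0$. Since $I'=-KI\tan\rho$, the inequality \eqref{ode} says that $-(JI)'>K\big(R(z^2)+c\big)I$. Integrating gives
\[ K\int_\rho^{\pi/2}\big(R(z^2)+c\big)\,\dd\nu<J(\rho)I(\rho) \qquad\text{for } 0\leq\rho<\tfrac\pi2 . \]
This proves \eqref{barrier} for $\rho\geq0$. As $J(0)=0$, it also gives $\int_0^{\pi/2}R(z^2)\,\dd\nu<-c/2$.

Since $J'(0)\geq0$, evaluating \eqref{ode} at $0$ shows that $\beta^2<1-\delta$. Thus $R(z_+^2)\leq c$ on $[-\frac\pi2,0]$, an interval of $\nu$-measure $\frac12$. So for $\rho<0$ the left-hand side of \eqref{barrier} is negative, while the right-hand side is non-negative.

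Finally, assume \eqref{linear}. The quartic $y^4-(1-\delta)y^2+2c$ is negative between its positive roots $y_1<y_2$, and $(y_2-y_1)^2=1-\delta-2\sqrt{2c}$. Hence there is a $\beta$ with $[\beta,\beta+\frac\pi2\delta]\subset(y_1,y_2)$. The function $z=\beta+\delta\rho$ has $J=0$ and satisfies \eqref{ode}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_sphere}}

Let $\mu=3K^{-1/3}\leq3$, and take $\delta=\delta_n$ in Theorem \ref{thm_evol}. Then
\[ \frac1\delta=1+\mu ,\qquad 1-\delta=\delta\mu ,\qquad \frac1K=\frac{\mu^3}{27} ,\qquad 2c=\frac{\delta^2\mu^3}{27} . \]

\subsubsection*{The barrier}

Suppose first that $2\leq\mu\leq3$. After division by $\delta^2$, the condition \eqref{linear} becomes
\[ (1+\mu)\big(\mu-2(\mu/3)^{3/2}\big)>\pi^2/4 . \]
The second factor is concave in $\mu$, and it exceeds $0.9$ at $\mu=2$ and at $\mu=3$. So the left-hand side exceeds $2.7$, and a barrier exists.

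Now suppose that $\mu\leq2$. On $[0,\frac\pi2]$, take
\[ z=\beta+x ,\qquad x=\sqrt\delta\,\tan\big(\sqrt\delta\,\rho\big) ,\qquad \beta=\mu\sqrt{\delta/24} . \]
Then $x'=\delta+x^2$, and $x\leq\delta\tan\rho$ by the convexity of the tangent. We have $J=zx^2$ and
\[ J'=(\delta+x^2)(x^2+2xz)\leq3xz(\delta+x^2) . \]
Therefore
\[ J\tan\rho-\frac{J'}K\geq z\Big[\Big(\frac1\delta-\frac3K\Big)x^3-\frac{3\delta}Kx\Big] . \]
Since $2c\leq2cz/\beta$, the left-hand side of \eqref{ode} minus the right-hand side is at least
\[ z\big(A_3x^3-3\beta x^2+A_1x+A_0\big) , \]
where
\begin{align*}
A_3 &= \frac1\delta-1-\frac3K=\mu\Big(1-\frac{\mu^2}9\Big)\geq\frac59\,\mu , \\
A_1 &= 1-\delta-\frac{3\delta}K-3\beta^2=\delta\mu\Big(1-\frac{\mu^2}9-\frac\mu8\Big)\geq\frac{11}{36}\,\delta\mu , \\
A_0 &= (1-\delta)\beta-\beta^3-\frac{2c}\beta=\frac{\delta^2\mu^3}\beta\Big(\frac1{216}-\frac\mu{576}\Big)>0 .
\end{align*}
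Moreover, $4A_3A_1\geq\frac{55}{81}\delta\mu^2>\frac38\delta\mu^2=9\beta^2$. Hence $A_3x^2-3\beta x+A_1>0$, and \eqref{ode} holds. By Lemma \ref{lem_ode}, a barrier $z$ exists in this case as well.

\subsubsection*{Existence up to time $1/\varepsilon$}

Choose $\varepsilon$ as in Theorem \ref{thm_evol}, and let $T=1/\varepsilon$. At $t=0$ we have $U=|\nabla^1f|^2/K=0$, so $U\prec z$. By Theorem \ref{thm_comp}, this relation persists on $[0,T]$ as long as the flow exists. Lemma \ref{lem_max} gives $U<\bar k$, and thus
\[ |\dd u|\leq|\nabla^su|+|\dd f|\leq\sqrt{K\bar k}+\max_M|\dd f| . \]
Consequently the flow exists on $[0,T]$, and $U\prec z$ at time $T$.

\subsubsection*{Long-time existence and decay}

For $t\geq T$ the connection is trivial, and $U=|\dd u|^2/K$. Lemma \ref{lem_bochner} becomes
\[ \tfrac12\partial_tU\leq\tfrac12\Delta U+K(U^2-U) . \]
The function $\tilde U=e^{2K\delta(t-T)}U$ therefore satisfies
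\[ \tfrac12\partial_t\tilde U\leq\tfrac12\Delta\tilde U+K\big(\tilde U^2-(1-\delta)\tilde U\big) . \]
This implies \eqref{main_ineq} for $\tilde U$, with $Z=0$. By Theorem \ref{thm_comp} and Lemma \ref{lem_max},
\[ |\dd u|^2\leq K\bar k\,e^{-2K\delta(t-T)} . \]
So the flow exists for all time. For large $t$, the image of $u(\cdot,t)$ lies in a contractible ball. Since $u(\cdot,t)$ is homotopic to $f$, the proof is complete. \qed

\subsection{Proof of Theorem \ref{thm_symm}}

Take $\delta=\frac14$ in Theorem \ref{thm_evol}, so that $2c\leq\frac1{16}$. Then
\[ 1-\delta-2\sqrt{2c}\geq\frac14>\frac{\pi^2}{64} , \]
and Lemma \ref{lem_ode} provides a barrier. The last two steps of the preceding proof use only the existence of a barrier, so they apply unchanged. \qed

\section{Implications and Examples} \label{sec_cor}

\subsection{Maps to Spheres}

\begin{proof}[Proof of Corollary \ref{cor_area}]
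By Theorem \ref{thm_sphere}, it suffices to show that $\delta_n^2K>m-1$. Since $(1+\mu)^{-2}>1-2\mu$, we have $\delta_n^2K>K-6K^{2/3}$. This settles the case $n-m\geq6n^{2/3}$.

For the second case, $\delta_n^2K$ increases with $n$, so we may assume that $K=4m$. If $m\geq7$, then $K>27$ and $\delta_n>\frac12$, which suffices. For $m=2,\dots,6$, the number $\delta_n^{-2}$ is at most $6.25$, $5.4$, $4.9$, $4.5$, $4.2$ respectively, while $K/(m-1)$ equals $8$, $6$, $\frac{16}3$, $5$, $4.8$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_limit}]
A homotopically non-trivial map $M^n\to S^m$ has $m\leq n$, so Theorem \ref{thm_sphere} gives $D(n)\geq\delta_n$. The identity map of $S^n$ gives $D(n)\leq1$.
\end{proof}

Let $D(n,m)$ be the corresponding infimum for the fixed target $S^m$. Suppose that $n-m\geq2$, and scale both factors of $S^m\times S^{n-m}$ to have $\Ric=n-1$. The projection to the unit $m$-sphere then has $2$-dilation $\frac{n-1}{m-1}$. Hence
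\[ \delta_n\sqrt{\frac{n-1}{m-1}}\leq D(n,m)\leq\frac{n-1}{m-1} . \]
Both bounds tend to $1$ as $n\to\infty$ and $m/n\to1$. When $m=n$, an area-decreasing map decreases volume, so Bishop's inequality shows that it is not onto. Thus $D(n,n)=1$.

We do not obtain the exact constant $1$ for every $m$ close to $n$, nor the optimal order of growth for $m$ much smaller than $n$.

\begin{ques*}
Is $D(n,m)\geq1$ for the pairs $m<n$ not covered by Theorem \ref{thm_sphere}? For fixed $m$, how fast does $D(n,m)$ grow with $n$?
\end{ques*}

\subsection{Rescaling and Projective Spaces}

Suppose that $\Ric_M\geq\lambda>0$. Multiplying the metric by $\lambda/(n-1)$ normalizes the Ricci bound, and it multiplies the $2$-dilation by $(n-1)/\lambda$. So every homotopically non-trivial map $f:M^n\to S^m$ with $m\geq2$ satisfies
\[ \Dil_2f\geq\frac{\delta_n\,\lambda}{\sqrt{(n-1)(m-1)}} . \]
This applies to every Einstein manifold of positive scalar curvature, whatever its Weyl tensor.

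The Fubini--Study metrics on $\mathbb{CP}^d$ and $\mathbb{HP}^d$ have $1\leq\kappa\leq4$. Multiplying them by $4$ and applying Theorem \ref{thm_symm} gives the following.

\begin{cor}
Let $M$ be a closed $n$-manifold with $\Ric_M\geq\lambda>0$. Let $N$ be $\mathbb{CP}^d$ or $\mathbb{HP}^d$ with the Fubini--Study metric, and let $r=\min\{n,\dim N\}$. Then every map $f:M\to N$ with
\[ \Dil_2f<\frac{\lambda}{16\sqrt{(n-1)(r-1)}} \]
is null-homotopic.
\end{cor}

\subsection{Manifolds without Small Two-Cycles}

One might hope to prove such criteria by restricting $f$ to surfaces of bounded area. The circle bundles of Wang and Ziller \cite{WZ} show that a Ricci bound does not provide such surfaces in the relevant homology classes.

Let $a>b>0$ be coprime. Let $M^5$ be the circle bundle with Euler class $(a,b)$ over the product of two spheres of curvature $8$. Give it the connection metric for which the unit vertical one-form has differential $F_1\,\dd A_1+F_2\,\dd A_2$, with $F_1$ and $F_2$ constant. Choose the length of the fibers so that $F_1^2+F_2^2=8$. The eigenvalues of the Ricci tensor are $\frac12(F_1^2+F_2^2)$ and $8-\frac12F_i^2$, so $\Ric_M\geq4$.

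The generator of $H_2(M)\cong\mathbb Z$ projects to $\pm(b,-a)$. Hence every homologically non-trivial surface in $M$ has area at least $\pi a/2$, which is arbitrarily large. The threshold in Theorem \ref{thm_sphere} is nevertheless independent of $a$ and $b$.

These examples also show the role of the path $\nabla^s$. The pull-back of the generator of $H^2$ of the second sphere is $a$ times a generator of $H^2(M)$. So $M$ carries a non-trivial line bundle with curvature of size $O(1/a)$, and this bundle has no unit section. Small curvature alone does not produce a unit section of controlled energy. Our argument obtains one by deforming the parallel section $f$.

\section{Comments on other approaches and earlier results} \label{sec_comments}

Along the mean curvature flow of a graph, the curvature of $M$ enters through the sums $\sum_k\kappa_M(e_i\wedge e_k)/(1+\lambda_k^2)$; see \cite[section 4]{TTW}. The unequal weights are the source of the sectional curvature hypotheses in Theorem \ref{thm_TTW}. When those hypotheses hold, that method gives more than ours: better constants, targets that need not be symmetric, and a homotopy through area-decreasing maps.

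The ordinary harmonic map heat flow involves only the Ricci curvature of $M$. Lee and Wan \cite{LW} apply it under the condition $\lambda_1^2+\lambda_2^2\leq2$, which bounds the initial energy density. The twisting in \eqref{flow} removes the need for such a bound.

Several ingredients have precedents. That the $2$-dilation bounds the curvature of a pulled-back connection is the starting point of Llarull's theorem \cite{Ll}. That theorem needs only scalar curvature, but it assumes that $M$ is spin and concerns the degree. Linear paths of connections on a trivial bundle occur in spectral flow arguments, for instance in the proof of Llarull's theorem in odd dimensions by Li, Su and Wang \cite{LSW}. Carrying an estimate along a path of connections of small curvature is in the spirit of Uhlenbeck's construction of the Coulomb gauge \cite{Uh}.

Finally, Theorem \ref{thm_comp} is a form of the symmetrization method of Talenti \cite{Ta} and Bandle \cite{Ba}. Symmetrization was combined with isoperimetric inequalities under Ricci bounds by B\'erard, Besson and Gallot \cite{BBG}. Here it is applied to the energy density, because the flux of $Z$ through a level set can be estimated although $\dv Z$ cannot.

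\end{document}
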